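\documentclass[12pt]{article}
\usepackage{a4,amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{cl}[thm]{COROLLARY}
\newtheorem{lem}[thm]{LEMMA}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\x}{{\bf x}}
\newcommand{\y}{{\bf y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mm}{\mathsf m}
\newcommand{\Tr}{{\rm Tr}\,}
\newcommand{\dG}{{\rm d}\Gamma}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}\newcommand{\cW}{\mathcal W}
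\newcommand{\fX}{\mathfrak X}\newcommand{\fC}{\mathfrak C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Pf}{P_{\rm f}}\newcommand{\Ps}{P_{\rm s}}\newcommand{\Pp}{P_{\rm p}}
\newcommand{\Nf}{\cN_{\rm f}}
\newcommand{\out}{{\rm out}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\no}[1]{{:}#1{:}}

\begin{document}
\title{\bf The low-lying spectrum of heavy atoms in strong magnetic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the bottom of the spectrum of the many-body Pauli Hamiltonian of an atom in a homogeneous magnetic field $B=\eta Z^3$, in the limit of large nuclear charge $Z$. The only hypothesis is that the density matrix (DM) theory of Lieb, Solovej and Yngvason fills a single level on each field line, with a gap to the next. For neutral atoms this holds once $\eta$ exceeds a universal constant. The total energy is of order $Z^3$, and we resolve the individual levels, whose spacing is of order $Z$. The ground state is non-degenerate and has exactly the angular momentum predicted by the discrete density matrix theory of Hainzl and Seiringer. The excitation spectrum is that of free chiral bosons on the rim of the atom, with frequencies that we compute from DM theory. We also find the first and second differences of the energy in the number of electrons.
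\end{abstract}

\section{Introduction}

A heavy atom in a magnetic field $B$ of order $Z^3$ is elongated along the field, and semiclassical theories do not describe it. Lieb, Solovej and Yngvason \cite{LSY} showed that the leading term of its energy is given by a density matrix (DM) functional. Hainzl and Seiringer \cite{HS} resolved this functional into angular momentum channels. In the resulting discrete density matrix (DDM) theory they proved that, for large $B/Z^3$, the lowest channels carry one electron each. This configuration underlies the standard picture of atoms in neutron star fields \cite{Lai}. We ask whether the many-body ground state has the same quantum numbers, and what lies above it.

In units with $\hbar=2m_e=e=1$ the Hamiltonian is
\begin{equation}
H=\sum_{j=1}^N\Big\{[\boldsymbol\sigma_j\cdot(-i\nabla_j+{\bf A}(\x_j))]^2-\frac Z{|\x_j|}\Big\}+\sum_{i<j}\frac1{|\x_i-\x_j|}
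\end{equation}
on $\bigwedge^NL^2(\R^3;\mathbb C^2)$, where ${\bf A}(\x)=\frac12(0,0,B)\times\x$. Its ground state energy is denoted by $E(N)$. We use cylindrical coordinates $\x=(\x_\perp,z)=(r,\varphi,z)$ and call the eigenspaces of $\mm=i\partial_\varphi$ {\it channels}. The operator $\mathsf L=\sum_j\mm_j$ commutes with $H$. The lowest Landau band consists of the spin-down functions with transverse factors
\[
\phi_m(\x_\perp)=\Big(\frac B{2\pi\, m!}\Big)^{1/2}\Big(\frac{Br^2}2\Big)^{m/2}e^{-im\varphi-Br^2/4},\qquad m\ge0 .
\]
Thus the DDM configuration has $\mathsf L=L_0\equiv N(N-1)/2$.

Throughout, $N\to\infty$ with $\lambda=N/Z$ and $\eta=B/Z^3$ fixed. Let $\rho^{\rm DM}$ be the DM density for nuclear charge $1$, particle number $\lambda$ and field $\eta$ (see Section \ref{dm}). Put
\[
V=-|\x|^{-1}+\rho^{\rm DM}*|\x|^{-1},\qquad h^{\rm DM}_r=-\partial_z^2+V(r,z),\qquad R=(2\lambda/\eta)^{1/2}.
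\]
Let $\epsilon_1(r)$ and $\epsilon_2(r)$ be the bottom of the spectrum of $h_r^{\rm DM}$ on even and on odd functions. They are its two lowest min-max values. If $\epsilon_1(r)<0$, let $f_r>0$ be the normalized ground state. Our hypothesis is
\begin{equation}\label{S}
\epsilon_1(R)<\inf_{r>0}\epsilon_2(r). \tag{S}
\end{equation}
It says that the DM atom is a cylinder of radius $R$ in which only the lowest level is filled. By Lemma \ref{ddm}, {\it condition \eqref{S} holds for every $\lambda<2$ if $\eta\ge\eta_0(\lambda)$}. In particular it covers neutral atoms.

The excitation energies involve two quantities. The first is
\begin{equation}
v=\epsilon_1'(R)/(\eta R),
\end{equation}
which is positive by Lemma \ref{ddm}. The second is the screened Coulomb energy of the charge wave $\sigma_j=e^{ij\varphi}f_R(z)^2\,\delta(r-R)/(2\pi R)$ on the rim of the cylinder:
\begin{align}
W_j&=\sup_{g\in\dot H^1(\R^3)}\Big\{2\,{\rm Re}\int\bar g\,\sigma_j-\frac1{4\pi}\int|\nabla g|^2-\mathcal X(g)\Big\}>0,\label{W}\\
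\mathcal X(g)&=\frac\eta\pi\int_{r<R}\big\langle gf_r,(h^{\rm DM}_r-\epsilon_1(r))^{-1}gf_r\big\rangle_{L^2(\R)}\,d\x_\perp .\nonumber
\end{align}
The inverse is taken to be zero on $f_r$. We set
\begin{equation}
\omega_j=j\,(v+W_j),\qquad j\ge1,
\end{equation}
and write $p(\ell)$ for the number of partitions of $\ell$.

\begin{thm}[Ground state and excitation spectrum]\label{main}
Assume \eqref{S}. There are $c,C>0$ such that the following holds for large $N$.
\begin{enumerate}
\item[(i)] The ground state of $H$ is non-degenerate. It has $\mathsf L=L_0$ and all spins down.
\item[(ii)] For every integer $\ell$, the spectrum of $H$ on $\{\mathsf L=L_0+\ell\}$ is bounded below by $E(N)+cZ\min\{|\ell|,Z^c\}$.
\item[(iii)] For fixed $\ell\ge0$, the part of this spectrum below $E(N)+Z^2(\ln Z)^{-C}$ consists of exactly $p(\ell)$ eigenvalues, counted with multiplicity. They are
\begin{equation}
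E(N)+Z\sum_{j\ge1}n_j\omega_j+o(Z),\qquad n_j\in\mathbb N_0,\quad\sum_jjn_j=\ell .
\end{equation}
\end{enumerate}
\end{thm}

Hence the eigenvalues of $(H-E(N))/Z$ converge one by one to those of free bosons with frequencies $\omega_j$. The spectral gap is $Z\min_j\omega_j+o(Z)$. Differences of DDM orbital energies would give only $jv$ in place of $\omega_j$.

\begin{thm}[Ionization energies]\label{ion}
Assume \eqref{S}, and let $\mu^{\rm DDM}$ be the highest filled level of DDM theory. With $Z$ and $B$ the same in all terms,
\begin{align}
E(N)-E(N-1)&=\mu^{\rm DDM}+O(Z(\ln Z)^C)=Z^2\epsilon_1(R)+o(Z^2),\\
E(N+1)-2E(N)+E(N-1)&=Z(v+W_0)+o(Z).\label{second}
\end{align}
In particular, the energy is strictly convex in the electron number at $N$.
\end{thm}

Earlier rigorous work on heavy atoms in strong fields concerns the ground state energy, density and current \cite{LSY,HS,HS2,F}, and bounds on ionization energies \cite{I}. For $B\sim Z^3$ the exchange energy, which is neglected in \cite{HS}, is expected to be of order $Z^2\ln Z$, far above the level spacing. The angular momentum of the ground state of a one-electron atom was found in \cite{AHS}. For fixed $N$ and $B\to\infty$, effective one-dimensional Hamiltonians were derived in \cite{BSY,BD}. We know of no earlier determination of the level spacing of heavy neutral atoms.

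Chiral bosons are familiar as the edge modes of two-dimensional quantum Hall droplets \cite{Wen,GPS,CTZ}, and their algebra goes back to \cite{ML}. For mean-field bosons, excitation spectra were derived in \cite{Sei,LNSS}. The scale treated there corresponds here to the longitudinal excitations, of order $Z^2$. These are virtually present in the ground state, and we must work a factor $Z$ below them.

Sections \ref{dm} and \ref{one} treat the mean-field problem, and Section \ref{dec} expands $H$ around it. In Section \ref{bounds} we compare $H$ with a sum of squares, up to an error $Z(\ln Z)^C$. Completing squares with cubic corrections to the fermion operators is an idea of Christiansen, Hainzl and Nam \cite{CHN}, inspired by Brooks \cite{Br}; see \cite{BNPSS} for earlier rigorous bosonization of particle-hole pairs. The additional difficulty here is the gapless rim. We control it by using that all its excitations raise $\mathsf L$, and that screening is never complete. Section \ref{edge} derives the edge Hamiltonian to precision $o(Z)$, up to a constant which need not be computed. Section \ref{proofs} completes the proofs.

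\section{The DM and DDM theories}\label{dm}

The DM functional is
\[
\cE^{\rm DM}[\Gamma]=\int\Tr[-\partial_z^2\Gamma_{\x_\perp}]\,d\x_\perp-Z\int\frac{\rho_\Gamma}{|\x|}+\frac12\|\rho_\Gamma\|_{\rm C}^2,\qquad
\|\rho\|_{\rm C}^2=\iint\frac{\overline{\rho(\x)}\rho(\y)}{|\x-\y|}.
\]
Here $0\le\Gamma_{\x_\perp}\le B/2\pi$ on $L^2(\R)$, $\rho_\Gamma(\x)=\Gamma_{\x_\perp}(z,z)$ and $\int\rho_\Gamma\le N$. We use the following results of \cite{LSY}. A minimizer exists, and its density is unique. The energy satisfies $E^{\rm DM}(N,Z,B)=Z^3E^{\rm DM}(\lambda,1,\eta)$. As $\eta\to\infty$, $E^{\rm DM}(\lambda,1,\eta)/(\ln\eta)^2$ tends to a function that is strictly decreasing for $0<\lambda<2$. By convexity, $\cE^{\rm DM}[\Gamma]$ exceeds its minimum by at least half the squared Coulomb distance from $\rho_\Gamma$ to the minimizing density.

DDM theory is the restriction to $\Gamma_{\x_\perp}=\sum_m|\phi_m(\x_\perp)|^2\Gamma_m$ with $0\le\Gamma_m\le1$. Let $h_m^{\rm DDM}$ be $-\partial_z^2$ plus the average of the self-consistent potential against $|\phi_m|^2d\x_\perp$, and let $\mu_m^0=\inf{\rm spec}\,h_m^{\rm DDM}$. We use the following results of \cite[Sects.~2 and 3]{HS}.
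\begin{enumerate}
\item[(a)] $E^{\rm DDM}/Z^3\to E^{\rm DM}(\lambda,1,\eta)$.
\item[(b)] The minimizer is unique. It fills the lowest negative levels of $\bigoplus_mh_m^{\rm DDM}$ with at most $N$ particles, and $\Gamma_m=0$ for $m\ge N$. The energy is convex in $N$, and its right derivative is the $(N+1)$-st level.
\item[(c)] $\mu^0_m$ increases with $m$, strictly as long as it is negative, and $m(\mu_m^0-\mu_{m-1}^0)$ is non-increasing.
\end{enumerate}

From now on we rescale lengths by $1/Z$ and energies by $Z^2$, keeping the same symbols. With $\eps=1/Z$, and $T$ the Pauli operator for the field $\beta=\eta Z$, the Hamiltonian becomes
\[
\mathsf H=\sum_j(T_j-|\x_j|^{-1})+\eps\sum_{i<j}|\x_i-\x_j|^{-1}.
\]
The spacing to be resolved is $\eps$. If $\rho^0$ is the three-dimensional DDM density, the self-consistent potential is $V_Z=-|\x|^{-1}+\eps\rho^0*|\x|^{-1}$. The ground state of $h_m^{\rm DDM}$ is $f_m^0$, and $u_m^0=\phi_mf_m^0$, with spin down.

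Constants $c,C>0$ depend only on $\lambda$ and $\eta$, and $N$ is large. We write $A\prec A'$ if $A\le C(\ln N)^CA'$, and $A=O_\prec(A')$ if $|A|\prec A'$.

\section{Properties of the mean-field Hamiltonian}\label{one}

\begin{lem}[DDM levels]\label{ddm}
Let $2m/\beta\to r^2>0$. Then $\mu_m^0\to\epsilon_1(r)$. If $\epsilon_1(r)<0$, then $f^0_m\to f_r$ in $H^1$ and
\begin{equation}\label{slope}
Z(\mu^0_{m+1}-\mu^0_m)\to\epsilon_1'(r)/(\eta r)>0 .
\end{equation}
Condition \eqref{S} holds if $\lambda<2$ and $\eta\ge\eta_0(\lambda)$. Under \eqref{S} we have $\rho^0=\sum_{m<N}|u_m^0|^2$, $\|\eps\rho^0\|_\infty\prec1$, $\|\eps\rho^0\|_4\le C$, and $\eps\rho^0\to\rho^{\rm DM}$ in $L^{3/2}$.
\end{lem}

\begin{proof}
The nuclear potential $V_m(z)=\int|\phi_m|^2|\x|^{-1}d\x_\perp$ is at most $\min\{|z|^{-1},C(\beta/(m+1))^{1/2}\}$. Since $\|f\|_\infty^2\le\|f\|\|f'\|$, this gives
\begin{equation}\label{vm}
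V_m\le-\tfrac18\partial_z^2+Cl_m^2,\qquad l_m=\ln(2+N/(m+1)).
\end{equation}
With $t=Cl_m^2$ we get $\Gamma_m\le2t(h_m^{\rm DDM}+2t)^{-1}\le2t(-\frac12\partial_z^2+t)^{-1}$, so $\Gamma_m(z,z)\le Cl_m$. Now $\eps\sum|\phi_m|^2=\eta/2\pi$ and $\eps\sum_{m<N}l_m^4\le C$. Hence $\eps\rho^0\prec1$, and by Jensen's inequality $\eps\rho^0$ is uniformly bounded in $L^4$ on unit balls. So $\eps\rho^0*|\x|^{-1}$ is bounded in $C^{1,1/4}(\R^3)$. By (a), $\|\eps\rho^0-\rho^{\rm DM}\|_{\rm C}\to0$. It follows that $V_Z-V$ and its gradient tend to zero uniformly.

The measure $|\phi_m|^2d\x_\perp$ concentrates on the circle of radius $r$, and integration by parts gives
\begin{equation}\label{diff}
h^{\rm DDM}_{m+1}-h^{\rm DDM}_m=\int|\phi_{m+1}|^2\,(\beta|\x_\perp|)^{-1}\partial_rV_Z\,d\x_\perp .
\end{equation}
Thus $h_m^{\rm DDM}-h_r^{\rm DM}\to0$ and $Z(h^{\rm DDM}_{m+1}-h^{\rm DDM}_m)\to\partial_rV/(\eta r)$, both in norm. Perturbation theory gives the stated limits. If the limit in \eqref{slope} were zero, (c) would make $\epsilon_1$ constant on $[r,\infty)$. This contradicts $\epsilon_1(r')\ge-1/r'$.

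On odd functions, $h_r^{\rm DM}$ and $h_m^{\rm DDM}$ are bounded below by $-\partial_z^2-|z|^{-1}\ge-1/4$. Let $\lambda<\lambda'<2$. By (a) and (b), the $(N+1)$-st DDM level is at most
\[
\frac{E^{\rm DM}(\lambda',1,\eta)-E^{\rm DM}(\lambda,1,\eta)}{\lambda'-\lambda}+o(1),
\]
which is below $-1$ for large $\eta$. Then $\mu_N^0\le-1$, so $\epsilon_1(R)\le-1$ and \eqref{S} holds.

Assume \eqref{S}. Averaging over $r$ shows that $h_m^{\rm DDM}\ge\inf\epsilon_2-o(1)$ on odd functions, for all $m$. So the $N$ lowest levels are $\mu_0^0<\dots<\mu_{N-1}^0$, which gives the formula for $\rho^0$ and the global $L^4$ bound. Finally $\eps\rho^0\to(\eta/2\pi)1_{r<R}f_r^2$ almost everywhere, and both sides have mass $\lambda$. The convergence therefore holds in $L^1$, and hence in $L^{3/2}$.
\end{proof}

We assume \eqref{S} from here on. Fix $0<\delta_0<1/2$ with $\epsilon_1(R\sqrt{1+\delta_0})<\inf\epsilon_2$, and let $N'=\lceil(1+\delta_0)N\rceil$. Let $h=T+V_Z$, acting on all Landau bands. For $0\le m<N'$ let $\mu_m$ and $u_m$ be its lowest eigenvalue and eigenfunction in channel $m$. Define
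\begin{gather*}
\gamma=\sum_{m<N}|u_m\rangle\langle u_m|,\qquad\Ps=\sum_{m<N'}|u_m\rangle\langle u_m|,\qquad\Pp=\Ps-\gamma,\qquad\Pf=1-\Ps,\\
\mu=\tfrac12(\mu_{N-1}+\mu_N),\qquad e=|h-\mu|,\qquad\hat e=1+e,\qquad\zeta=e^{-i\varphi}.
\end{gather*}
States in the range of $\Ps$ are called {\it slow}, and those in the range of $\Pf$ {\it fast}.

\begin{lem}[Inclusion of higher Landau bands]\label{full}
The $\mu_m$ are simple in their channels, and the $u_m$ have spin down. Uniformly in ${\bf a}\in\R^3$,
\begin{equation}\label{gap}
T+|\x-{\bf a}|^{-1}\prec\hat e,\qquad e\Pf\ge c\Pf,\qquad c\eps|m-N+\tfrac12|\le|\mu_m-\mu|\prec1 .
\end{equation}
If $m/N\to1$, then $\mu_m-\mu_m^0=o(\eps)$ and $Z(\mu_{m+1}-\mu_m)\to v$. With suitable phases,
\begin{equation}\label{shift}
\|(T+\beta)^{1/2}(u_m-u_m^0)\|\prec(m+1)^{-1/2},\qquad\|u_{m+1}-\zeta u_m\|\prec(m+1)^{-1/2}.
\end{equation}
On the channels $|m-N|\le N^{1/2}$, uniformly in $s\ge-o(1)$,
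\begin{equation}\label{rshift}
\|[\zeta,\Pf(e+s)^{-1}]\|\prec N^{-1/2}.
\end{equation}
\end{lem}

\begin{proof}
Let $\Pi_0$ project onto the lowest Landau band, and let $\Lambda=(1-\partial_z^2)^{1/2}$. The Hardy and diamagnetic inequalities give $|\x|^{-2}\le4(T+\beta)$. On the range of $1-\Pi_0$ we have $T\ge2\beta$, so the compression of $|\x|^{-1}$ is at most $C\beta^{-1/2}T$ there. With \eqref{vm} this yields $|\x|^{-1}\le\frac12T+C(\ln N)^2$. Magnetic translations give the first bound in \eqref{gap}.

In channels $m<0$ we have $h\ge\beta$. In a channel $m\ge0$ the diagonal blocks of $h$ with respect to $\Pi_0$ are $h_m^{\rm DDM}$ and an operator $\ge T/2\ge\beta$. Since $\int|\x|^{-2}dz=\pi/r$, the off-diagonal block $A_m$ satisfies
\[
\|A_m\Lambda^{-1}\|^2\le Cy_m,\qquad y_m=1+(N/(m+1))^{1/2}.
\]
By the Schwarz inequality, $h\ge(h_m^{\rm DDM}-C\beta^{-1}y_m\Lambda^2)\oplus\beta/2$. So the min-max values of $h$ in channel $m$ and of $h_m^{\rm DDM}$ differ by $O_\prec(N^{-1/2})$. This proves simplicity and $e\Pf\ge c\Pf$. The two components of the eigenvalue equation now give
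\[
\|T^{1/2}(1-\Pi_0)u_m\|^2\prec y_m/\beta,\qquad\|\Lambda(\Pi_0u_m-u_m^0)\|\prec y_m/\beta,
\]
and hence the first bound in \eqref{shift}.

For $N/2\le m<N'$ we have $\|A_m\|\le C$. Also $\|A_mu_m^0\|\le CN^{-1/2}$, because $V_Z(\sqrt{2m/\beta},z)$ may be subtracted from $V_Z$ in $A_m$. The identity $(\mu_m-\mu_m^0)\av{u_m^0,u_m}=\av{A_mu_m^0,u_m}$ gives $|\mu_m-\mu_m^0|\prec N^{-3/2}$. The remaining claims on $\mu_m$ follow from \eqref{slope}, (c) and $\mu_m\le\mu_m^0$.

Using $\int|\partial_r|\x|^{-1}|\,dz=2/r$ in \eqref{diff}, we get $\|\Lambda^{-1}(h^{\rm DDM}_{m+1}-h^{\rm DDM}_m)\Lambda^{-1}\|\le C/(m+1)$. So $\|f^0_{m+1}-f^0_m\|\prec1/(m+1)$. An explicit computation gives $\|\phi_{m+1}-\zeta\phi_m\|^2\le C/(m+1)$, and \eqref{shift} follows.

For $m$ near $N$, the resolvent $(h-\mu+1)^{-1}$ in channel $m$ equals $|\phi_m\rangle\langle\phi_m|\otimes(h_m^{\rm DDM}-\mu+1)^{-1}+O(\eps)$. This gives \eqref{rshift} for $s=1$. For other $s$, the commutator is obtained from the one for $s=1$ by multiplying on both sides by the uniformly bounded operator $\Ps+\Pf(e+1)(e+s)^{-1}$.
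\end{proof}

\begin{lem}[Coulomb estimates]\label{coul}
Let $m<N'$. Then $\|ru_m\|\le C$ and $\|\bar u_mf\|_{\rm C}\prec\|f\|$. For $f$ in channel $n$,
\begin{equation}\label{form}
\|\bar u_mf\|_{\rm C}^2\prec(1+|m-n|)^{-1}\|f\|^2 .
\end{equation}
The density $\rho$ of $\gamma$ satisfies $\|\rho-\rho^0\|_{\rm C}\prec1$ and, for all $\x$ and $1\le K\le N$,
\begin{equation}\label{dens}
\eps\int\frac{\rho(\y)}{|\x-\y|^2}\,d\y\le C,\qquad\eps\int\frac{\rho(\y)\exp(-K|\x-\y|)}{|\x-\y|^2}\,d\y\prec\frac1K .
\end{equation}
Moreover $\eps\rho$ is dominated by a sequence that converges in $L^{3/2}$.
\end{lem}

\begin{proof}
The first bound follows from $(\beta r/2-m/r)^2\le T+\beta$ in channel $m$. Next, $\|\bar uf\|_{\rm C}^2\le\|f\|^2\,\||u|^2*|\x|^{-1}\|_\infty$, and \eqref{gap} applies to $u=u_m$ and $u=u_m^0$. On the angular harmonic $j\neq0$ we have $(-\Delta)^{-1}\le(-\Delta_\perp)^{-1}$, and the radial kernel of the latter is at most $1/(2|j|)$. Hence
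\[
\|\bar u_mf\|_{\rm C}^2\le\frac1{|m-n|}\int\Big(\int|u_mf|\,d\x_\perp\Big)^2dz\le\frac{\|\partial_zu_m\|\,\|f\|^2}{|m-n|},
\]
which is \eqref{form}. By \eqref{shift}, $\|\rho-\rho^0\|_{\rm C}\prec\sum_{m<N}\|u_m-u_m^0\|\prec1$.

Finally $\rho\le2\rho^0+2\rho'$ with $\rho'=\sum_{m<N}|u_m-u_m^0|^2$. By \eqref{shift} and the Hardy and Sobolev inequalities, $\|\rho'*|\x|^{-2}\|_\infty+\|\rho'\|_{3/2}\prec1$. The last claims follow from Lemma \ref{ddm}.
\end{proof}

\section{Decomposition of the QM Hamiltonian}\label{dec}

Let
\[
w^{(K)}(\x)=\frac{1-\exp(-K|\x|)}{|\x|}=\int e^{ik\cdot\x}\,d\nu_K(k),\qquad d\nu_K=\frac{K^2\,dk}{2\pi^2k^2(k^2+K^2)} .
\]
Both $w^{(K)}$ and $\nu_K$ increase with $K$, and $\nu_K$ has mass $K$. We write $w$ and $\nu$ for $K=N^4$, and $\mathsf H_w$ for the Hamiltonian with pair interaction $w$. Corollary \ref{global} will show that this replacement is harmless.

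Let $\fC$ be the Hilbert space of functions $g=\int\check g(k)e^{ik\cdot\x}d\nu$, with $\|g\|=\|\check g\|_{L^2(\nu)}$. Then $\av{g,w*\sigma}=\int\bar g\sigma$ and $\|w*\sigma\|\le\|\sigma\|_{\rm C}$. Let $(g_\xi)$ be a real orthonormal basis of $\fC$. For expressions linear in $g$ we write $A_k=A(e^{ik\cdot\x})$ and
\[
A\cdot A'=\sum_\xi A(g_\xi)A'(g_\xi)=\int A_kA'_{-k}\,d\nu .
\]
Put $\theta_\omega(k)=(1+|\omega|+k_z^2)^{-1/2}$ and $\theta=\theta_0$. We have $1-\partial_z^2\prec\hat e$, and the $k_z$-marginal of $\nu$ has density $(2\pi)^{-1}\ln(1+N^8/k_z^2)$. Therefore
\begin{equation}\label{theta}
\begin{gathered}
\|(\hat e+|\omega|)^{-1/2}e^{ik\cdot\x}\hat e^{-1/2}\|\prec\theta_\omega(k),\qquad\int\theta\,d\nu\prec1,\\
\int\theta_\omega^2\,d\nu\prec\min\{(1+|\omega|)^{-1/2},N^4(1+|\omega|)^{-1}\}.
\end{gathered}
\end{equation}
In particular $\|\hat e^{-1/2}g\hat e^{-1/2}\|\prec\|g\|$.

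We work in the Fock space $\cF$, with vectors of at most $2N$ particles. The number operator is $\hat N$. Colons denote Wick ordering with respect to the Slater determinant $\Omega$ of $\gamma$. Complete the $u_m$ to an orthonormal basis $(u_\alpha)$. The quasiparticle operators are $c_\alpha=a_\alpha^*$ on the range of $\gamma$ and $c_\alpha=a_\alpha$ otherwise. Put ${\bf c}\psi=\sum u_\alpha\otimes c_\alpha\psi$. Let $\cN$, $\Nf$, $H_0$ and $H_{\rm f}$ have the forms $\av{{\bf c}\psi,\phi\,{\bf c}\psi}$ with $\phi=1$, $\Pf$, $e$ and $e\Pf$, respectively. By \eqref{gap} and the Pauli principle,
\begin{equation}\label{pauli}
\av{\psi,H_0\psi}\ge\big\|\min\{e,\eps(\cN+1)\}^{1/2}{\bf c}\psi\big\|^2\ge c\eps\|\cN\psi\|^2 .
\end{equation}

Let $\fX=\fX_+\oplus\fX_-$ be the space of Hilbert--Schmidt operators $x=x_++x_-$ with $x_+=\Pf x\gamma$ and $x_-=\gamma x\Pf$. Put
\[
b(x)=\dG(x)^*,\qquad|x|_s=N^{1/2}\|\hat e^{s/2}x\hat e^{s/2}\| .
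\]
Since $x$ has rank at most $2N$, $|x|_s$ controls the corresponding Hilbert--Schmidt norm. For $x\in\fX_+$ the anticommutation relations give
\begin{equation}\label{pair}
\begin{gathered}
\|b(x)\psi\|\le\min\{\|x\|_2\|\Nf^{1/2}\psi\|,\ \|e^{-1/2}x\|_2\|H_{\rm f}^{1/2}\psi\|\},\\
b(x)b(x)^*\le b(x)^*b(x)+\|x\|_2^2 .
\end{gathered}
\end{equation}
For $x,y\in\fX_+$ they give
\begin{equation}\label{ccr}
[b(x),b(y)^*]=\av{x,y}+\no{\dG(x^*y-yx^*)} .
\end{equation}
The last term conserves $\cN$ and is bounded by $\|x\|\|y\|\cN$.

Define $\cK g=\sqrt\eps\,(\Pf g\gamma+\gamma g\Pf)$, $x_k=\cK e^{ik\cdot\x}$ and $\cB=\cK\cK^*=\int|x_k\rangle\langle x_k|\,d\nu$. We have $\|\cK g\|_2^2\le2\eps\int\rho|g|^2$. By \eqref{theta} and \eqref{dens},
\begin{equation}\label{xk}
|x_k|_0\le C,\qquad|x_k|_{-1}\prec\theta(k),\qquad\|\cB\|_2^2\le4\eps^2\iint\rho(\x)\rho(\y)w(\x-\y)^2\le C .
\end{equation}
We split the density fluctuation as $\sqrt\eps\,\no{\dG(g)}=F(g)+S(g)+D(g)$, where
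\begin{gather*}
F(g)=\dG(\cK g),\qquad S(g)=\sqrt\eps\,\no{\dG(\Ps g\Ps)},\\
D(g)=\sqrt\eps\,\dG(\Pf g\Pf+\Pf g\Pp+\Pp g\Pf).
\end{gather*}
Wick's theorem yields, with a constant $E_0$,
\begin{gather}
\mathsf H_w-\mu\hat N=E_0+H_0+\eps\,\no{\dG(U)}+\tfrac12\no{(F+S+D)\cdot(F+S+D)},\label{wick}\\
U=w*\rho-|\x|^{-1}*\rho^0-\int e^{ik\cdot\x}\gamma e^{-ik\cdot\x}\,d\nu .\nonumber
\end{gather}
Call a symmetric operator $U'$ {\it admissible} if it commutes with $\mm$ and $\|\hat e^{-1/2}U'\hat e^{-1/2}\|\prec1$. By Lemma \ref{coul} and \eqref{theta}, $U$ is admissible. An admissible operator has $\Pp U'\gamma=0$, so
\begin{equation}\label{adm}
\eps\,\no{\dG(U')}=b(x)+O_\prec(\eps(\cN+H_0)),\qquad x=x^*\in\fX,\quad|x|_{-1}\prec\sqrt\eps .
\end{equation}

Put $g_{mn}=w*(\bar u_mu_n)$. Then $\|g_{mn}\|^2\prec(1+|m-n|)^{-1}$, and $g_{mn}\perp g_{m'n'}$ unless $m-n=m'-n'$. Let
\[
{\bf S}\psi=\sum_\xi g_\xi\otimes S(g_\xi)\psi=\sqrt\eps\sum_{m,n<N'}g_{mn}\otimes\no{a_m^*a_n}\psi .
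\]
Let ${\bf S}^+$, ${\bf S}^0$, ${\bf S}^-$ be the parts with $m>n$, $m=n$, $m<n$. For normalized $\psi$ we write $\av\cdot$ for expectations, and
\[
\cT=\|{\bf S}^-\psi\|^2+\tfrac12\|{\bf S}^0\psi\|^2,\qquad\cE=\eps\av{(\cN+1)(H_0+1)},\qquad\cE'=\eps\av{(\cN+1)^2}.
\]

\begin{lem}[Form bounds]\label{forms}
We have
\begin{gather}
|\av{\no{F\cdot F}}|\prec\av{H_0+1},\qquad|\av{\no{F\cdot(S+D)}}|\prec(\cE'\av{H_0})^{1/2},\label{f1}\\
|\av{\no{D\cdot(2S+D)}}|\prec\cE+(\cE\cE')^{1/2},\label{f2}\\
\tfrac12\av{\no{S\cdot S}}=\cT+O_\prec(\cE),\qquad\cT\prec\cE',\qquad|\av{[S(g),S(g)^*]}|\prec\|g\|^2\cE .\label{f3}
\end{gather}
Consequently $\pm(\mathsf H_w-\mu\hat N-E_0-H_0)\prec H_0+1$. Moreover
\begin{equation}\label{crude}
\mathsf H_w-\mu\hat N\ge E_0+H_0-O_\prec(N^{1/3}).
\end{equation}
\end{lem}

\begin{proof}
Split $S=S^{\rm d}+S^{\rm a}+S^{\rm c}$ into the parts that conserve $\cN$, annihilate a pair and create a pair. At most $j$ slow particle-hole pairs have $|m-n|=j$. The Schwarz inequality, applied for each $j$, therefore gives
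\begin{equation}\label{sa}
\int\|S^{\rm a}_k\phi\|^2d\nu\prec\eps\|\cN\phi\|^2,\qquad\|\Pp g\gamma\|_2\prec\|g\| .
\end{equation}
By \eqref{theta} the first bound also holds for $S^{\rm d}$, and $\|\Ps g\Ps\|\prec\|g\|$. Since ${\bf S}^-$ and ${\bf S}^0$ create no pairs, $\cT\prec\cE'$. The last bound in \eqref{f3} follows by Wick ordering $\eps\,\dG([\Ps g\Ps,\Ps\bar g\Ps])$. Wick ordering of $\cT$ produces no constant, because ${\bf S}^-\Omega={\bf S}^0\Omega=0$. It gives
\begin{equation}\label{contr}
\tfrac12\av{\no{S\cdot S}}=\cT+\eps\sum_m\Big(\sum_{n<N}\|g_{mn}\|^2-s_m\Big)\av{\no{a_m^*a_m}},
\end{equation}
where $s_m=\sum_{n<m}\|g_{mn}\|^2+\frac12\|g_{mm}\|^2\prec1$. This proves \eqref{f3}.

Since $\|D_k\phi\|\le C\sqrt\eps\|\cN\phi\|$, we also have
\begin{equation}\label{ell1}
\int\theta(k)\|A_k\phi\|\,d\nu\prec\sqrt\eps\,\|\cN\phi\|\qquad\text{for }A=S^{\rm d},\,S^{\rm a},\,D .
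\end{equation}
Each monomial shifts $\cN$ by a fixed amount, so powers of $\cN+1$ can be moved across a scalar product. For $\no{F\cdot F}$ use \eqref{pair}, with the weight $e^{-1/2}$ on one factor. Next,
\[
\no{F\cdot(S+D)}=2\,{\rm Re}\int(S+D)_k\,b(x_{k,+})\,d\nu .
\]
Let $S^{\rm d}$, $S^{\rm c}$ and $D$ act on the left vector. Let $S^{\rm a}$, which commutes with $b(x_{k,+})$ and $H_{\rm f}$, act on the right vector. Then \eqref{pair} and \eqref{ell1} give \eqref{f1}.

Up to adjoints, the terms in \eqref{f2} are $\int\sum(d_k)_{\alpha\alpha'}c_\alpha^*A_{-k}c_{\alpha'}\,d\nu$, with $D_k=\dG(d_k)$ and $A$ as in \eqref{ell1}. Each block of $d_k$ has a fast leg and satisfies $\|\hat e^{-1/2}d_k\hat e^{-1/2}\|\prec\sqrt\eps\,\theta(k)$. These terms are thus
\[
\prec\eps\,\|(\cN+1)^{1/2}\hat e^{1/2}\Pf{\bf c}\psi\|\,\|(\cN+1)^{1/2}\hat e^{1/2}{\bf c}\psi\|,
\]
which gives \eqref{f2}. The consequence follows from \eqref{adm} and $\cE+\cE'\le C\av{H_0+1}$.

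For \eqref{crude} let $K=N^{1/3}$. As $w\ge w^{(K)}$ and $w^{(K)}$ is positive definite,
\[
\sum_{i<j}w(\x_i-\x_j)\ge\dG(w^{(K)}*\rho^0)-\tfrac12\|\rho^0\|^2_{\rm C}-\tfrac12K\hat N .
\]
Now use $\eps(|\x|^{-1}-w^{(K)})*\rho^0\prec K^{-2}$ and $E_0\le\Tr(h-\mu)\gamma-\frac\eps2\|\rho^0\|_{\rm C}^2+\frac\eps2\|\rho-\rho^0\|_{\rm C}^2$.
\end{proof}

\section{Upper and lower bounds to the QM energy}\label{bounds}

On $\fX$ define $\cA_0x=ex+xe$, $\mathsf sx=x_+-x_-$ and $\cA=\cA_0+\cB\ge c$. For an operator $\mathsf X$ on $\fX$ put $\overline{\mathsf X}x=(\mathsf Xx^*)^*$. The operator $\mathsf s\cA$ is self-adjoint and invertible in the scalar product $\av{\cdot,\cA\,\cdot}$. Let $\cP$ be its spectral projection for $(0,\infty)$, and let $\cD=\cP-1_{\fX_+}$. Since $\overline\cA=\cA$ and $\overline{\mathsf s}=-\mathsf s$, we have $\overline\cP=1-\cP$ and $\overline\cD=-\cD$. All these operators commute with rotations about the axis.

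The next lemma is the usual diagonalization of a quadratic boson Hamiltonian (compare \cite{NNS}), with bounds in the norms $|\cdot|_s$. Sums of rank-one operators may be integrals.

\begin{lem}[Bogoliubov projection]\label{bog}
We have $|\cA^{-1}x_k|_1\prec\theta(k)$, and
\begin{equation}\label{nuc}
\cD=\sum_i|y_i\rangle\langle y_i'|\qquad\text{with}\qquad\sum_i|y_i|_1|y_i'|_0\prec1 .
\end{equation}
There is a map $\tau:\fX_-\to\fX_+$ with $\overline\tau=\tau^*$, $\|\tau\|_2\le C$, $\|\tau\|\le1-c$ and
\begin{equation}\label{graph}
\cP=\begin{pmatrix}1\\-\tau^*\end{pmatrix}(1-\tau\tau^*)^{-1}\begin{pmatrix}1&\tau\end{pmatrix}.
\end{equation}
It has the form $\tau=\sum_i|y_{i,+}\rangle\langle t_i|$ with $\sum_i|y_i|_1\|t_i\|_2\prec1$.
\end{lem}

\begin{proof}
Let $G=(\cA-i\omega\mathsf s)^{-1}$ and $G_0=(\cA_0-i\omega\mathsf s)^{-1}$. Then $\|\cA_0^{1/2}G\cA_0^{1/2}\|\le1$, and
\begin{equation}\label{res}
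\cD=\frac1{2\pi}\int_\R(G-G_0)\,\mathsf s\,d\omega,\qquad G-G_0=-G_0\cB G_0+G_0\cB G\cB G_0 .
\end{equation}
By \eqref{xk}, $\|\cD\|_2\le C$.

Let $x\in\fX_+$ and $y=G_0x=\int_0^\infty\exp(it\omega-te)\,x\exp(-te)\,dt$. For every function $\phi$ we have $\|\phi(e)y\|\le C\|\phi(e)x\|$. Since $(e-i\omega)y=x-ye$ and $\|e\gamma\|\prec1$, it follows that
\[
\|(\hat e+|\omega|)^{1/2}y\|\prec\|(\hat e+|\omega|)^{-1/2}x\| .
\]
Taking adjoints treats $\fX_-$. With \eqref{theta} we get
\[
|G_0x_k|_1\prec\theta_\omega(k),\qquad|G_0x_k|_0\prec(1+|\omega|)^{-1/2}\theta_\omega(k).
\]
Also $|\av{x_k,Gx_{k'}}|\prec\theta(k)\theta(k')$. Inserting $\cB=\int|x_k\rangle\langle x_k|d\nu$ in \eqref{res}, we bound the sum in \eqref{nuc} by $\iint(1+|\omega|)^{-1/2}\theta_\omega^2\,d\nu\,d\omega\prec1$. The bound on $\cA^{-1}x_k$ follows from $G=G_0-G_0\cB G$ at $\omega=0$.

We have $\av{x,\mathsf sy}=\av{x,\cA(\mathsf s\cA)^{-1}y}$. So $\mathsf s\cP\ge0\ge\mathsf s(1-\cP)$, and the blocks $\cP_{++}$ and $(1-\cP)_{--}$ are $\ge1$. Hence $\ker\cP$ is the graph of a contraction $-\tau$ over $\fX_-$. The range of $\cP$ is a graph over $\fX_+$ and is $\mathsf s$-orthogonal to $\ker\cP$, so it is the graph of $-\tau^*$. This gives \eqref{graph} and $\overline\tau=\tau^*$. The remaining claims follow from $(1-\tau\tau^*)^{-1}=\cP_{++}\le C$ and $\tau=\cD_{+-}(1-\tau^*\tau)$.
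\end{proof}

Write ${\bf b}\psi=\sum_ix_i\otimes b(x_i)\psi$, with $(x_i)$ an orthonormal basis of $\fX$. The component ${\bf b}_+\psi$ lies in $\fX_+\otimes\cF$, and $\av{{\bf b}_+\psi,\cA_0{\bf b}_+\psi}\le\av{\cN H_0}$. The other component will only occur after a Hilbert--Schmidt operator has been applied. Define
\[
Y_\psi=\tau{\bf b}_-\psi=\sum_iy_{i,+}\otimes b(t_i)\psi,\qquad{\bf d}\psi={\bf b}_+\psi+Y_\psi,\qquad\Theta=\tfrac12\sum_ib(y_{i,+})^*b(t_i).
\]
The operator $\Theta$ creates two fast particles and two holes. For $x\in\fX_+$ let
\[
\cI(x\otimes\psi)=\sum_\alpha u_\alpha\otimes[c_\alpha,b(x)^*]\psi .
\]
Since $\overline\tau=\tau^*$, we have $[{\bf c},\Theta]\psi=\cI Y_\psi$. The comparison form is
\begin{equation}
\cQ=\cQ(\psi)=\|e^{1/2}({\bf c}\psi+\cI Y_\psi)\|^2+\eps\|\psi\|^2 .
\end{equation}

For $Y\in\fX_+\otimes\cF$, let $\|Y\|_*$ be the infimum of $\sum|x_i|_1\|(\cN+1)^{1/2}\psi_i\|$ over all representations $Y=\sum x_i\otimes\psi_i$. The commutator $[c_\alpha,b(x)^*]$ is a single creation operator. Anticommuting gives $\|\hat e^{1/2}\cI(x\otimes\psi)\|\le C|x|_1\|\psi\|$ and, for $\phi=e$ or $\phi=\Pf$,
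\begin{equation}\label{iso}
\av{{\bf c}\psi,\phi\,\cI Y}=\av{{\bf b}_+\psi,\phi Y+Y\phi},\qquad\av{\cI Y,\phi\,\cI Y}=\av{Y,\phi Y+Y\phi}+O_\prec(\eps\|Y\|_*^2).
\end{equation}
The error consists of the one-body operators with kernels $x_i^*\phi x_{i'}$ and $x_{i'}\phi x_i^*$, whose norms are at most $|x_i|_1|x_{i'}|_1/N$. Taking $\phi=e$ we obtain
\begin{equation}\label{square}
\av{H_0}-\|\cA_0^{1/2}{\bf b}_+\psi\|^2=\|e^{1/2}({\bf c}\psi+\cI Y)\|^2-\|\cA_0^{1/2}({\bf b}_+\psi+Y)\|^2+O_\prec(\eps\|Y\|_*^2).
\end{equation}
Let $\Pi$ be the projection onto $\Nf=0$.

\begin{lem}[Properties of $\cQ$]\label{Q}
Let $\|\psi\|=1$ and $\cN\le2N^{3/4}$ on $\psi$. Then
\begin{gather}
\av{H_0}\prec\cQ+1,\qquad\cE'\prec\cQ,\qquad\cE\prec N^{-1/4}\cQ+(\eps\cQ)^{1/2},\label{q1}\\
1\le C(\|\Pi\psi\|^2+\cQ),\qquad\av{\Pi\psi,H_0\Pi\psi}\le\cQ,\label{q2}\\
\|\av{x,{\bf d}\psi}\|^2+\|b(\cP^*x)\psi\|^2\prec|x|_{-1}^2\cQ\qquad(x\in\fX).\label{q3}
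\end{gather}
The normalized vector $\Phi_0$ proportional to $\sum_{n\le(\ln N)^2}(-\Theta)^n\Omega/n!$ satisfies
\begin{equation}\label{trial}
\cQ(\Phi_0)\le2\eps,\qquad\av{\Omega,\Phi_0}\ge c,\qquad\|\av{f,{\bf c}\Phi_0}\|\prec\sqrt\eps\,\|f\| .
\end{equation}
\end{lem}

\begin{proof}
On $\psi$, $\eps\cN$ times any power of $\ln N$ is $o(1)$. Apply \eqref{iso} with $\phi=\Pf$ and $Y=\tau\tau^*{\bf b}_+\psi$:
\[
\|\tau^*{\bf b}_+\psi\|^2=\av{{\bf c}\psi,\Pf\cI Y}\le\av\Nf^{1/2}\big(\|\tau\|\,\|\tau^*{\bf b}_+\psi\|+o(1)\av\Nf^{1/2}\big).
\]
By \eqref{pair}, $\|Y_\psi\|^2\le\|\tau\|_2^2+\|\tau^*{\bf b}_+\psi\|^2$. Using \eqref{iso} again, we find a constant $\vartheta<1$ with
\begin{equation}\label{contract}
\|\Pf\cI Y_\psi\|^2\le\vartheta\av\Nf+C\|\psi\|^2 .
\end{equation}
The triangle inequality now gives $\av\Nf\le C(\cQ+1)$. Repeat this with the weight $(\cN+a)^{1/2}$, where the constant $a$ is so large that $\vartheta(a+3)<a-1$. The result is
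\[
\av{(\cN+1)(\Nf+1)}\le CN^{3/4}\cQ+C\av{\cN+1}.
\]
For $s=0,1$ we have $\|(\cN+1)^{s/2}\hat e^{1/2}\cI Y_\psi\|^2\prec\av{(\cN+1)^s(\Nf+1)}$. Hence $\av{H_0}\prec\cQ+1$ and $\cE\prec N^{-1/4}\cQ+(\eps\cE')^{1/2}$. The second inequality in \eqref{pauli} gives $\cE'\prec\cQ+\cE$ in the same way. Together these prove \eqref{q1}.

Let $\psi_n$ be the component of $\psi$ with $\Nf=n$. By \eqref{contract},
\begin{equation}\label{rec}
\sqrt n\,\|\psi_n\|\le\xi_n+(\vartheta n+C)^{1/2}\|\psi_{n-2}\|,\qquad\sum\xi_n^2\le C\cQ .
\end{equation}
This recursion is contracting for large $n$, which gives the first bound in \eqref{q2}. The second holds because $\Pi$ annihilates $\cI Y_\psi$.

For $x\in\fX_+$ apply $[c_\alpha,b(x)^*]^*$ to the $\alpha$-th component of ${\bf c}\psi+\cI Y_\psi$, and sum over fast $\alpha$. The result has norm at most $\|e^{-1/2}x\|_2\cQ^{1/2}$. It differs from $\av{x,{\bf d}\psi}$ by at most
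\[
\sum_i\|x^*y_{i,+}\|\,\|\cN b(t_i)\psi\|\prec|x|_{-1}\cE^{1/2}.
\]
This bounds the first term in \eqref{q3}. For the second, \eqref{graph} gives $b(\cP^*x)\psi=\av{\cP^*x,{\bf d}\psi}$, and \eqref{nuc} gives $|\cD^*x|_0\prec|x|_{-1}$.

The terms of the series for $\Phi_0$ satisfy \eqref{rec} with $\xi_n=0$, so they decay exponentially. Only the last term contributes to ${\bf c}\Phi_0+\cI Y_{\Phi_0}$. Since $\|\av{f,\cI(x\otimes\psi)}\|\le2\|x\|\|f\|\|\psi\|$, \eqref{trial} follows.
\end{proof}

\begin{thm}[Two-sided bound]\label{two}
There is a constant $E_*=E_0+O_\prec(1)$ such that $\HH=\mathsf H_w-\mu\hat N-E_*$ satisfies
\[
\cQ(\psi)\prec\av{\psi,\HH\psi}\prec\cQ(\psi)\qquad\text{if }\cN\le2N^{3/4}\text{ on }\psi .
\]
\end{thm}

\begin{proof}
Let $\|\psi\|=1$. Put $X=\cP{\bf b}\psi=\cP{\bf d}\psi$, $J=\cK{\bf S}\psi$ and
\[
\cH=\av{H_0}-\|\cA_0^{1/2}{\bf b}_+\psi\|^2+\av{X,\cA X}.
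\]

{\it Step 1.} We claim that, with a constant $E_1$,
\begin{equation}\label{ident}
\av{\mathsf H_w-\mu\hat N}=E_1+\cH+2\,{\rm Re}\av{J,X}+\cT+O_\prec\big((\cE\cQ)^{1/2}\big).
\end{equation}
The form $\mathsf X=\cP^*\cA\cP$ satisfies $\mathsf X+\overline{\mathsf X}=\cA$. Expand $\av{{\bf b}\psi,\mathsf X{\bf b}\psi}$ and bring the pair operators into normal order. This gives $\|\cA_0^{1/2}{\bf b}_+\psi\|^2+\frac12\av{\no{F\cdot F}}$, plus the commutators from the block $\mathsf X_{--}=(\cD^*\cA\cD)_{--}$. By \eqref{ccr} and \eqref{nuc} these equal $\Tr\mathsf X_{--}+O_\prec(\eps\av\cN)$.

For real $g$ the operator $\dG(\cD^*\cK g)$ is anti-Hermitian, and $b((\cK g)_+)=b(\cP^*\cK g)+\dG(\cD^*\cK g)$. Hence
\[
\no{F\cdot(S+D)}=2\,{\rm Re}\int(S+D)_k\,b(\cP^*x_k)\,d\nu+\int[(S+D)_k,\dG(\cD^*x_{-k})]\,d\nu .
\]
In the first integral $S$ gives $2\,{\rm Re}\av{J,X}$. The contribution of $D$ is $O_\prec((\cE\cQ)^{1/2})$, by \eqref{q3} and $\|D_k\psi\|^2\le C\cE$. The second integral is $\eps\,\dG(U')$ with $U'$ admissible, because $|\cD^*x_k|_0\prec\theta(k)$. For $x=x^*$ we have $\av{b(x)}=2\,{\rm Re}\av{b(\cP^*x)}$. So by \eqref{adm} and \eqref{q3}, admissible terms are constant up to $O_\prec(\cE+(\eps\cQ)^{1/2})$. Now \eqref{f2}, \eqref{f3} and \eqref{q1} give \eqref{ident}.

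{\it Step 2.} For $|t|\le C$ let $X_t=X+t\cP\cA^{-1}J$, and define $Y_t$ by $X_{t,+}={\bf b}_+\psi+Y_t$. We have $\|S_k^{\rm c}\phi\|^2\le\|S^{\rm a}_{-k}\phi\|^2+C\|\phi\|^2$. Lemma \ref{bog}, \eqref{ell1} and \eqref{pauli} therefore give $\eps\|Y_t\|_*^2\prec\cE$. By \eqref{square} and $\cA\ge\cA_0$,
\begin{equation}\label{tsq}
\cH+2t\,{\rm Re}\av{J,X}+t^2\av{J,\cP\cA^{-1}J}\ge\|e^{1/2}({\bf c}\psi+\cI Y_t)\|^2+c\|X_{t,-}\|^2-O_\prec(\cE).
\end{equation}
For $t=0$ we have $Y_0=Y_\psi-\tau X_-$ and $\|e^{1/2}\cI\tau X_-\|\prec\|X_-\|$. Thus $\cQ\prec\cH+O_\prec(\cE)$.

Conversely $\av{X,\cA X}\le\av{{\bf d}\psi,\cA{\bf d}\psi}$, since $\cP$ is $\cA$-orthogonal. So \eqref{square} with $Y=Y_\psi$ and \eqref{q3} give
\[
\cH\le\cQ+\int\|\av{x_k,{\bf d}\psi}\|^2d\nu+O_\prec(\cE)\prec\cQ .
\]

{\it Step 3.} On $\fC$ let $\chi=\cK^*\cA_0^{-1}\cK$ and $\mathsf G=\cK^*\cP\cA^{-1}\cK\ge0$. By \eqref{xk}, $\|\chi\|\le C$ and $\Tr\chi\prec1$. With the bar denoting complex conjugation,
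\begin{equation}\label{screen}
\mathsf G+\overline{\mathsf G}=\cK^*\cA^{-1}\cK=\chi(1+\chi)^{-1}\le1-c_0
\end{equation}
for a constant $0<c_0<1$. By rotation invariance, $\av{J,\cP\cA^{-1}J}=\av{{\bf S}\psi,\mathsf G{\bf S}\psi}$ is the sum of the contributions of ${\bf S}^+$, ${\bf S}^0$ and ${\bf S}^-$. Diagonalize $\mathsf G$, and in the contribution of ${\bf S}^+$ reverse the order of the two factors. By \eqref{f3} this costs $O_\prec(\cE\,\Tr\mathsf G)$, and it gives $\av{{\bf S}^-\psi,\overline{\mathsf G}{\bf S}^-\psi}$. The components of ${\bf S}^0$ commute, so there $\mathsf G$ can be replaced by $\frac12(\mathsf G+\overline{\mathsf G})$. Hence
\begin{equation}\label{marg}
\av{J,\cP\cA^{-1}J}\le(1-c_0)\cT+O_\prec(\cE).
\end{equation}

Take $t=(1-c_0)^{-1}$ in \eqref{tsq} and multiply by $1-c_0$. With \eqref{marg} this gives
\[
\cH+2\,{\rm Re}\av{J,X}+\cT\ge c_0\cH-O_\prec(\cE).
\]
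The choice $t=-1$ bounds the same expression above by $2\cH+2\cT+O_\prec(\cE)\prec\cQ$. By \eqref{q1}, $(\cE\cQ)^{1/2}\prec N^{-1/8}\cQ+\eps^{1/4}\cQ^{3/4}$. Young's inequality proves the theorem with $E_*=E_1-\eps(\ln N)^C$. Taking $\psi=\Omega$ shows $|E_*-E_0|\prec1$.
\end{proof}

The operator $\cL=\no{\dG(\mm-N+\frac12)}$ is conserved. It equals $\mathsf L-L_0$ if $\hat N=N$. The {\it sector} $(q,\ell)$ is the subspace $\hat N=N+q$, $\cL=\ell$. On the range of $\Pi$,
\begin{equation}\label{chiral}
\cL=\sum_m|m-N+\tfrac12|\,c_m^*c_m\ge\cN^2/4,\qquad H_0\ge c\eps\cL .
\end{equation}

\begin{cl}[Global bounds]\label{global}
On vectors with at most $2N$ particles, $\HH\ge0$ and $H_0\prec\HH+1$. On $\ker\Pi$ we have $1\prec\HH$, and in the sector $(q,\ell)$ we have $\min\{\eps|\ell|,1\}\prec\HH$. Finally
\begin{equation}\label{cut}
0\le\mathsf H-\mathsf H_w\prec N^{-2}(\HH+1).
\end{equation}
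\end{cl}

\begin{proof}
The operator $\HH-H_0$ changes $\cN$ by at most $4$. By Lemma \ref{forms}, a function $f(\cN)$ with Lipschitz constant $a$ therefore satisfies
\begin{equation}\label{ims}
\pm[f,[f,\HH]]\prec a^2(H_0+1).
\end{equation}
Choose $f_1^2+f_2^2=1$, with $f_1$ supported in $\cN\le2N^{3/4}$, $f_2$ in $\cN\ge N^{3/4}$, and $a\le CN^{-3/4}$. On the support of $f_2$, \eqref{pauli} and \eqref{crude} give $\HH\ge\frac12H_0\ge1$. The localization error $O_\prec(N^{-3/2}(H_0+1))$ is absorbed by \eqref{q1}. Thus
\[
\cQ(f_1\psi)+\av{f_2\psi,(H_0+1)f_2\psi}\prec\av{\psi,\HH\psi}.
\]
All claims except the last follow from \eqref{q1}, \eqref{q2} and \eqref{chiral}. For \eqref{cut} use $0\le|\x|^{-1}-w\le N^{-4}|\x|^{-2}$, Hardy's inequality, and $\dG(T+\beta)\prec H_0+N^2$.
\end{proof}

\section{The edge Hamiltonian}\label{edge}

Let $M=\lceil N^\delta\rceil$, with $\delta>0$ small and fixed. The {\it window} is $\cW=\{m:|m-N+\frac12|<M\}$. Its inner half, $|m-N+\frac12|\le M/2$, is denoted by $\cW'$. Factorize $\cF=\cF_{\rm in}\otimes\cF_\out$, where $\cF_{\rm in}$ is built on the $u_m$ with $m\in\cW$. We identify $\cF_\out$ with the vectors having no quasiparticle in $\cF_{\rm in}$. Put
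\[
\varrho_j=\sum_{m,\,m+j\in\cW}\no{a_{m+j}^*a_m},\qquad g_j=w*(e^{ij\varphi}|u_N|^2),\qquad W_j^Z=\av{g_j,(1+\chi)^{-1}g_j}\ge0 .
\]
In this section $|q|\le1$ and $q^2/2\le\ell\le M/2$. In such a sector $\Pi$ has rank $p(\ell-q^2/2)$, and on its range only orbitals in $\cW'$ are excited.

\begin{thm}[Reduction to the edge]\label{eff}
There are numbers $E_{**}$ and $t_m$, independent of the sector, with $t_{m+1}-t_m=v+o(1)$ uniformly in $\cW'$, such that the following holds. For fixed $i$, uniformly over the sectors with $p(\ell-q^2/2)\ge i$, the $i$-th eigenvalue of $(\HH-E_{**})/\eps$ differs by $o(1)$ from the $i$-th eigenvalue of
\begin{equation}\label{heff}
\sum_{m\in\cW'}t_m\no{a_m^*a_m}+\tfrac12W_0^Zq^2+\sum_{j\ge1}W_j^Z\varrho_j\varrho_j^*
\end{equation}
in the same sector of $\cF_{\rm in}$.
\end{thm}

Let $\cG$ be the subspace with at most $M$ quasiparticles in $\cF_\out$. On $\cG$ we have $\cN\le3M$, so a Wick monomial of degree at most $4$ is bounded by $CM^2$ times the Hilbert--Schmidt norm of its kernel. We write $O_M(t)$ for a bound $M^Ct$, with $C$ independent of $\delta$. For forms on $\cG$ this is meant relative to $H_0+1$. The sign $\approx$ means equality up to $O_M(N^{-1/8})$. We take $\delta$ so small that all such errors are $o(1)$.

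\begin{lem}[Truncation]\label{trunc}
For fixed $i$, the $i$-th eigenvalues in a sector of $\HH$ and of its compression to $\cG$ differ by $O(N^{-2})$, if one of them is below $N^{-1/4}$.
\end{lem}

\begin{proof}
By Corollary \ref{global} the spectrum below $N^{-1/4}$ is finite. By \eqref{chiral}, vectors of the sector with $\cN\ge M/4$ lie in $\ker\Pi$, so $H_0+1\prec\HH$ on them. Let $\HH\Psi=E\Psi$ with $E\le N^{-1/4}$ and $\|\Psi\|=1$.

Take $n=\lceil4/\delta\rceil$ cutoff functions $f_1,\dots,f_n$ of $\cN$ that rise from $0$ to $1$ within $[M/4,M/2]$, with Lipschitz constants $Cn/M$. Put $f_0=1$, and require $f_{s-1}=1$ within distance $4$ of the support of $f_s$. By \eqref{ims},
\[
\|(H_0+1)^{1/2}f_s\Psi\|^2\prec\av{f_s\Psi,(\HH-E)f_s\Psi}\prec M^{-2}\|(H_0+1)^{1/2}f_{s-1}\Psi\|^2 .
\]
Thus $\Psi$ is within $N^{-3}$ of $\cG$ in the form norm. The min-max principle finishes the proof.
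\end{proof}

All forms are now compressed to $\cG$. Write $\HH=\HH_\out+\mathbb V$, where $\mathbb V$ collects the monomials in \eqref{wick} that contain some $a_m$ or $a_m^*$ with $m\in\cW$. Let $F^\out$ be the part of $F$ without such operators, and let $P_\out=1-\sum_{m\in\cW}|u_m\rangle\langle u_m|$. Define
\begin{gather*}
r_m^*=\sum_\xi\no{a^*(P_\out g_\xi u_m)F^\out(g_\xi)},\\
\mathbb V_1=\sum_{|j|<2M}F^\out(g_j)\varrho_j+\sum_{m\in\cW}(r_m^*a_m+a_m^*r_m).
\end{gather*}
The kernel of $r_m^*$ is a projection of
\[
\mathsf k_m(\x)=u_m(\x)\,\cK w_\x,\qquad w_\x=w(\x-\cdot).
\]
By \eqref{dens}, $\|\cK w_\x\|_2\le C$. Hence $\mathbb V_1$ is a bounded operator of norm $O_M(1)$.

\begin{lem}[Second order formula]\label{pert}
On the part of $\cF_\out\cap\cG$ where $\cL\le M$, the operator $\HH_\out$ has a simple lowest eigenvalue $E_\out=O_M(\sqrt\eps)$. Its eigenvector $\Phi$ lies in the sector $(0,0)$ and satisfies $\|\Phi-\Phi_0\|=O_M(N^{-1/4})$. The reduced resolvent $\cR$ satisfies $\|\cR\|\prec1$. Up to $O_M(\eps^{3/2})$, the lowest $p(\ell-q^2/2)$ eigenvalues of $\HH$ on $\cG$ in a sector are those of
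\begin{equation}\label{so}
E_\out+\av{\Phi,\mathbb V\Phi}-\eps\av{\Phi,\mathbb V_1\cR\mathbb V_1\Phi}\qquad\text{on }\cF_{\rm in}.
\end{equation}
\end{lem}

\begin{proof}
The parts of $\mathbb V$ that come from $H_0$ and $U$ consist of $O(M)$ terms of size $O_M(\eps)$. The part from $\no{(S+D)\cdot(S+D)}$ is $O_M(\eps)$, by \eqref{f2} and \eqref{f3} applied to this form and to its compression to $\cF_\out$. The kernels of $F-F^\out$ have rank at most $2M$, so each such factor gains $(\eps M)^{1/2}$ in the proof of \eqref{f1}. Up to $O_M(\eps)$, there remain the products of $F^\out$ with a bilinear term having a leg in the window. By \eqref{shift} and Lemma \ref{coul},
\begin{equation}\label{gj}
\|g_{mn}-g_{m-n}\|=O_M(N^{-1/2})\qquad(m,n\in\cW).
\end{equation}
Therefore $\mathbb V=\sqrt\eps\,\mathbb V_1+O_M(\eps)$.

On $\cF_\out$, $\HH_\out$ is a compression of $\HH$ and inherits Corollary \ref{global}. By \eqref{chiral}, $\Omega$ spans the range of $\Pi$ in $\cF_\out\cap\{\cL\le M\}$. So at most one eigenvalue there lies below $(\ln N)^{-C}$. By Theorem \ref{two}, $\av{\Phi_0,\HH_\out\Phi_0}=O_M(\sqrt\eps)$. By \eqref{trial}, $\Phi_0$ is within $O_M(\sqrt\eps)$ of $\cF_\out$. This proves the claims on $E_\out$, $\Phi$ and $\cR$.

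Since $\cL\ge0$ on $\cF_{\rm in}$, only vectors of $\cF_\out$ with $\cL\le M/2$ occur in our sectors. There the eigenvalue $E_\out$ is isolated by a gap $(\ln N)^{-C}$, and $\mathbb V$ has form bound $O_M(\sqrt\eps)$ relative to $\HH_\out+1$. The Schur complement formula gives \eqref{so}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eff}]
By Lemmas \ref{trunc} and \ref{pert} it suffices to evaluate \eqref{so}, divided by $\eps$. We call a sequence {\it flat} if its successive differences are $o(1)$ uniformly in $\cW'$. The occupation numbers in $\cW\setminus\cW'$ are the same in all sectors and contribute to $E_{**}$.

{\it Step 1: the first order term.} By the conservation laws, $\eps^{-1}\av{\Phi,\mathbb V\Phi}$ is the sum of the window part of $(2\eps)^{-1}\no{S\cdot S}$ and of
\[
\sum_{m\in\cW}\big(\eps^{-1}(\mu_m-\mu)+\av{u_m,Uu_m}+d_m-d_m'\big)\no{a_m^*a_m},
\]
where
\[
d_m=\av{\Phi,\no{\dG(g_{mm})}\Phi},\qquad d_m'=\int\av{\Phi,\no{a^*(e^{ik\cdot\x}u_m)a(e^{ik\cdot\x}u_m)}\Phi}\,d\nu .
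\]
Since $\Nf$ is even on $\Phi_0$, we have $\av{\Phi_0,F(g)\Phi_0}=0$. So $\av{\Phi,\no{\dG(g)}\Phi}=O_M(N^{1/4}\|g\|)$ for axially symmetric $g$, and $d_m$ is flat by \eqref{gj}.

By \eqref{trial}, $\|\av{f,{\bf c}\Phi}\|=O_M(N^{-1/4}\|f\|)$. For $f=e^{ik\cdot\x}u_m$, \eqref{theta} also gives $\|a((1-\gamma)f)\Phi\|+\|\gamma f\|\prec\theta(k)$. Using one bound of each kind we get $d_m'=O_M(N^{-1/4})$.

The local part of $U$ gives a flat sequence, by \eqref{gj} and Lemma \ref{coul}. Its exchange part gives $-\sum_{n<N}\|g_{mn}\|^2$. Formula \eqref{contr} also holds for the window parts, since its coefficients involve only indices between $m$ and $N$. It turns the exchange term into $-s_m$. This sequence is flat, because \eqref{shift} and \eqref{form} give
\[
|s_{m+1}-s_m|\prec N^{-1}+\sum_{n\le m}(1+m-n)^{-1}(n+1)^{-1/2}\prec N^{-1/2}.
\]
Finally, by \eqref{gj} the window part of $\cT/\eps$ is
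\begin{equation}\label{bare}
\approx\tfrac12\|g_0\|^2q^2+\sum_{j\ge1}\|g_j\|^2\varrho_j\varrho_j^* .
\end{equation}

{\it Step 2: screening.} Again by the conservation laws,
\begin{equation}\label{2nd}
\av{\Phi,\mathbb V_1\cR\mathbb V_1\Phi}=\sum_{-M/2\le j<2M}\pi_j\varrho_j^*\varrho_j+\sum_{m\in\cW}(\Sigma_m^+a_m^*a_m+\Sigma_m^-a_ma_m^*).
\end{equation}
Here $\pi_j$, $\Sigma^+_m$ and $\Sigma_m^-$ are the expectations of $\cR$ in $F^\out(g_j)\Phi$, $r_m^*\Phi$ and $r_m\Phi$. By \eqref{pair} and \eqref{form}, $\pi_j\prec(1+|j|)^{-1}$. For $j>0$,
\begin{equation}\label{anom}
\varrho_j^*\varrho_j=\varrho_j\varrho_j^*+\sum_{m\in\cW}(1_{m+j\in\cW}-1_{m-j\in\cW})\,a_m^*a_m .
\end{equation}
When $m\in\cW'$ increases by one, the coefficient changes for only two values of $j$, both at least $M/2-1$. These one-body terms thus form a flat sequence. Apart from them, the first sum in \eqref{2nd} is $\pi_0q^2+\sum_{1\le j\le M/2}(\pi_j+\pi_{-j})\varrho_j\varrho_j^*$.

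We compute $\pi_j+\pi_{-j}$. By Lemma \ref{forms} and \eqref{adm},
\begin{equation}\label{h2}
\HH_\out\approx\HH\approx\HH_2\equiv E_0-E_*+H_0+\tfrac12\no{F\cdot F}.
\end{equation}
Let $x=\mathsf s\cA^{-1}\cK g_j$. Then $|x|_1\prec1$, and $[H_0,\dG(x)]=\dG(\cA_0\mathsf sx)$. In the commutator of $\frac12\no{F\cdot F}$ with $\dG(x)$, the first term of \eqref{ccr} gives $\dG(\cB\mathsf sx)$. After Wick ordering, the second term gives two kinds of monomials. The quartic ones have kernels of norm at most $C\|\cB\|_2\|x\|\prec\sqrt\eps$. The quadratic ones have kernels $\int x_{k,\pm}x_\mp x_{-k,\pm}d\nu$, of norm $O_\prec(\eps)$. Hence
\[
[\HH_2,\dG(x)]\approx\dG(\cA\mathsf sx)=F(g_j).
\]
Since $\HH\ge0$ and $\av{\Phi_0,\HH\Phi_0}\prec\eps$, we have $\HH\Phi_0\approx0$ in the dual of the form norm. So $(\HH_\out-E_\out)\dG(x)\Phi_0\approx F(g_j)\Phi_0$ in that norm. Project onto $\cF_\out$, apply $\cR$, and use $\av{\Phi_0,\dG(x)\Phi_0}=0$. This gives
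\[
\pi_j\approx\av{\Phi_0,F(g_j)^*\dG(x)\Phi_0}.
\]
Replacing $j$ by $-j$ replaces $x$ by $-x^*$, and $\pi_{-j}$ is real. By \eqref{ccr} and \eqref{screen},
\[
\pi_j+\pi_{-j}\approx\av{\Phi_0,[F(g_j)^*,\dG(x)]\Phi_0}\approx\av{\cK g_j,\mathsf sx}=\|g_j\|^2-W_j^Z .
\]
Subtracting from \eqref{bare} gives the two-body terms in \eqref{heff}.

{\it Step 3: the self-energy.} It remains to show that $\Sigma_m^\pm$ are flat. We need two truncations.

First, let $\mathsf k_m^{(K)}$ be $\mathsf k_m$ with $w$ replaced by $w^{(K)}$. By \eqref{dens}, $\|\mathsf k_m-\mathsf k_m^{(K)}\|\prec K^{-1/2}$. Since $|\nabla w^{(K)}|\le K/|\x|$ and $\|ru_m\|\le C$, we have $\|(\mm-m)\mathsf k_m^{(K)}\|\le CK$, with $\mm$ acting on $\x$. The choice $K=M^{2/3}$ gives
\begin{equation}\label{tail}
\|1_{|\mm-m|\ge M/4}\,\mathsf k_m\|\prec M^{-1/3}.
\end{equation}

Second, let $\cK'g=1_{\mm\notin\cW}(\cK g)1_{\mm\notin\cW}$, and define $x_k'$, $\cB'$, $F'$ and $\HH_2'$ accordingly. From $\|(\mm-n)e^{ik\cdot\x}u_n\|\le C|k|$ we get
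\[
\|x_k-x_k'\|_2^2\le C\eps\sum_{n<N}\min\{1,k^2/{\rm dist}(n,\cW)^2\}\le C\eps(M+|k|).
\]
Split $\nu=\nu_K+(\nu-\nu_K)$ with $K=N^{1/4}$. Use the last bound for the first part and \eqref{dens} for the second:
\begin{equation}\label{decouple}
\|\cB-\cB'\|_2+\sup_\x\|(\cK-\cK')w_\x\|_2\prec\sqrt\eps\,K^{3/2}+K^{-1/2}\prec N^{-1/8}.
\end{equation}

By \eqref{h2} and \eqref{decouple}, $\HH_\out\approx\HH_2'$. So $\Phi$, $E_\out$ and $\cR$ agree, in the sense of $\approx$, with the ground state $\Phi'$, energy $E'$ and reduced resolvent of $\HH_2'$ on the same space. In $\HH_2'$ the fast particles in the channels $\cW$ do not interact, and their number is conserved. The vector $\Phi'$ contains none of them, because it overlaps $\Omega$. Let $\Phi_1$ be the component of $\Phi_0$ with no quasiparticle in these channels. Then $\Phi_1\approx\Phi$, and $\cN\prec1$ on $\Phi_1$.

Let $m\in\cW'$. By \eqref{tail}, replacing $P_\out$ by $\Pf1_{\mm\in\cW}$ in $r_m^*$ changes $r_m\Phi_1$ and $r_m^*\Phi_1$ by $O_\prec(M^{-1/3})$. After this replacement $r_m\Phi_1=0$, so $\Sigma_m^-=o(1)$.

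By \eqref{decouple} we may also replace $F^\out$ by $F'$. Then $r_m^*\Phi_1$ has exactly one fast particle in the channels $\cW$. On such vectors $\HH_2'-E'$ acts as $e\otimes1+1\otimes\mathbb K$. The operator $\mathbb K$ acts on the other quasiparticles, and $\mathbb K\ge-o(1)$ by Corollary \ref{global}. Therefore
\[
\Sigma_m^+=\av{\Xi_m,1_{\mm\in\cW}\Pf(e+\mathbb K)^{-1}\Xi_m}+o(1),\qquad\Xi_m(\x)=u_m(\x)\,F'(w_\x)\Phi_1 .
\]
Since $\|F'(w_\x)\Phi_1\|\prec1$, \eqref{shift} gives $\Xi_{m+1}=\zeta\Xi_m+O_\prec(N^{-1/2})$. By \eqref{rshift} and the spectral theorem for $\mathbb K$, the unitary $\zeta$ commutes with $\Pf(e+\mathbb K)^{-1}$ up to $O_\prec(N^{-1/2})$ on these channels. It commutes with $1_{\mm\in\cW}$ except in two boundary channels, where \eqref{tail} applies. So $\Sigma_m^+$ is flat.

Altogether, $t_m$ is $\eps^{-1}(\mu_m-\mu)$ plus a flat sequence. Lemma \ref{full} gives $t_{m+1}-t_m=v+o(1)$.
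\end{proof}

\section{Proof of the main theorems}\label{proofs}

\begin{lem}[Convergence of the screened interaction]\label{conv}
For fixed $j$, $W_j^Z\to W_j$.
\end{lem}

\begin{proof}
With $\sigma_j^Z=e^{ij\varphi}|u_N|^2$ we have
\[
W_j^Z=\sup_g\Big\{2\,{\rm Re}\int\bar g\sigma_j^Z-\frac1{4\pi}\int(|\nabla g|^2+N^{-8}|\Delta g|^2)-\av{\cK g,\cA_0^{-1}\cK g}\Big\}.
\]
Here and in \eqref{W} it suffices to take $g$ in the angular harmonic $j$.

The Fourier transform of $e^{ij\varphi}|u_N^0|^2$ converges pointwise to that of $\sigma_j$. By the decay of the Bessel function $J_j$ and the $H^1$ bound on $f_N^0$, it is at most $C_j(1+|k_z|)^{-1}(1+|k_\perp|)^{-1/2}$. Dominated convergence, \eqref{shift} and Lemma \ref{coul} give $\|\sigma_j^Z-\sigma_j\|_{\rm C}\to0$.

The quantity $\av{\cK g,\cA_0^{-1}\cK g}$ is the sum of
\[
\eps\sum_{m<N}\av{gu_m,\Pf(h-\mu_m)^{-1}gu_m}
\]
and the same expression with $\bar g$. Let $g=e^{ij\varphi}\tilde g(r,z)\in C_0^\infty$, and let $2m/\beta\to r^2\in(0,R^2)$. Then $gu_m-\phi_{m-j}\,\tilde g(r,\cdot)f_r\to0$ in $L^2$. By the proofs of Lemmas \ref{ddm} and \ref{full}, $\Pf(h-\mu_m)^{-1}$ in channel $m-j$ converges in norm to the reduced resolvent of $h_r^{\rm DM}$. The Riemann sums therefore tend to $\mathcal X(g)$.

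If $g_Z\rightharpoonup g$ in $\dot H^1$, then $|g_Z-g|^2\rightharpoonup0$ in $L^3$. We have $\av{\cK g,\cA_0^{-1}\cK g}\le C\eps\int\rho|g|^2$, so the last claim of Lemma \ref{coul} and the density of $C_0^\infty$ give $\av{\cK g_Z,\cA_0^{-1}\cK g_Z}\to\mathcal X(g)$. Smooth trial functions now yield $\liminf W_j^Z\ge W_j$. Weak limits of the maximizers yield $\limsup W_j^Z\le W_j$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{ion}]
By \eqref{cut} we may work with $\HH$. Put $\bar t=\frac12(t_{N-1}+t_N)$. By \eqref{chiral}, the first term of \eqref{heff} in the sector $(q,\ell)$ is $\bar tq+(v+o(1))\ell$, in norm and uniformly for $\ell\le M/2$. The other terms are non-negative. The sector $(0,0)$ of $\cF_{\rm in}$ is spanned by $\Omega$. So the lowest eigenvalue of $\HH$ in that sector is $E_{**}+o(\eps)$. This is $O_\prec(\eps)$, by Theorem \ref{two} and \eqref{trial}.

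Let $q=0$. For $1\le\ell\le M/2$, Theorem \ref{eff} puts the spectrum at least $\eps v\ell/2$ above this eigenvalue. For $\ell>M/2$ and for $\ell<0$, Corollary \ref{global} gives $\eps M\prec\HH$. Undoing the scaling proves (ii).

By Corollary \ref{global}, the sector $(0,\ell)$ has at most $p(\ell)$ eigenvalues below $(\ln N)^{-C}$, and no other spectrum there. Since $p(0)=1$, the ground state is unique. The number of up spins is conserved, and vectors with an up spin lie in $\ker\Pi$. This proves (i).

For fixed $(q,\ell)$ and large $M$, the $\varrho_j$ act as on an infinite Fermi sea. In particular $[\varrho_j^*,\varrho_{j'}]=j\delta_{jj'}$ for fixed $j,j'\ge1$; compare \eqref{anom} and \cite{ML}. Let $\Omega_q$ be the Fermi sea with $N+q$ particles. The vectors $\prod_j\varrho_j^{n_j}\Omega_q$ with $\sum jn_j=\ell-q^2/2$ are orthogonal, and by their number they form a basis of the sector. On them $\varrho_j\varrho_j^*=jn_j$. By Theorem \ref{eff} and Lemma \ref{conv}, the low eigenvalues of $\HH$ in the sector are
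\[
E_{**}+\eps\Big(\bar tq+\tfrac12(v+W_0)q^2+\sum_jn_j\omega_j+o(1)\Big).
\]
For $q=0$ this is (iii).

Let $\mathsf e_q$ be the bottom of the spectrum of $\HH$ for $\hat N=N+q$. For $q=\pm1$ the argument used for (ii) shows that it is attained at $\ell=1/2$. Hence $\mathsf e_1+\mathsf e_{-1}-2\mathsf e_0=\eps(v+W_0)+o(\eps)$, which is \eqref{second}. Since $\mathsf e_q\ge0$ and $\mathsf e_0\prec\eps$, it also follows that $\mathsf e_{-1}\prec\eps$. Thus
\[
Z^{-2}(E(N)-E(N-1))=\mu+O_\prec(\eps)=\mu_{N-1}^0+O_\prec(\eps).
\]
Finally $\mu^{\rm DDM}=Z^2\mu^0_{N-1}$, and $\mu_{N-1}^0\to\epsilon_1(R)$ by Lemma \ref{ddm}.
\end{proof}

\begin{rem}[Other field strengths]
If \eqref{S} fails because several longitudinal levels are filled, each of them has its own rim. We expect one family of bosons for each rim, together with transfers of electrons between rims. Such transfers can lower $\mathsf L$, so \eqref{chiral} is lost, and that case is not covered here. Nor do we claim uniformity of the results as $\eta\to\infty$.
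\end{rem}

\end{document}
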